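\documentclass{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\newtheorem{introcor}[introthm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\bC}{\mathbb C}
\newcommand{\bN}{\mathbb N}
\newcommand{\bR}{\mathbb R}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\cH}{\mathcal H}
\newcommand{\oX}{\overline X}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\ang}[1]{\langle #1\rangle}

\title{\Large\textbf{On the type I conjecture for groups acting on CAT(0) cube complexes}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that a totally disconnected locally compact group acting properly and cocompactly on a CAT(0) cube complex has an amenable von Neumann algebra exactly when it has a cocompact amenable subgroup. This proves the type I conjecture of Caprace, Kalantar and Monod for such groups. We obtain the same characterization for proper actions with a rank one element, which need not be cocompact. In particular, the conjecture holds for all hyperbolic locally compact groups, unimodular or not. The main tool is a comparison of the standard and coarse bimodules of a Hecke algebra along relatively reduced elements.
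\end{abstract}

\section*{Introduction}

A discrete group is of type I only if it is virtually abelian \cite{Tho68}. Non-discrete groups of type I are far more varied, and include the reductive $p$-adic groups \cite{Ber74}. The Iwasawa decomposition provides each of the latter with a cocompact amenable subgroup, and Monod showed that every group belonging to a Gelfand pair has such a subgroup \cite{Mon20}. Caprace, Kalantar and Monod \cite{CKM23} conjectured that this is a general phenomenon:
\begin{quote}
\emph{Every second countable locally compact group of type I has a closed cocompact amenable subgroup.}
\end{quote}

Work on this question has concentrated on negative curvature. Houdayer and Raum \cite{HR19} proved that many groups acting on trees fail to be of type I, by showing that the group von Neumann algebra $L(G)$ is not amenable. The conjecture was established in \cite{CKM23} for trees and for hyperbolic groups with a uniform lattice, and by Glasner \cite{Gla23} for unimodular hyperbolic groups. The arguments for hyperbolic groups rest on boundary representations. Trees are also the subject of a very recent paper of Houdayer and Morando \cite{HM26}, which uses amalgamated free products, and we claim no novelty when the space is a tree.

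In this paper we settle the conjecture for groups acting geometrically on CAT(0) cube complexes, which may contain flats of any dimension. We only use that $L(G)$ is amenable, and under this weaker hypothesis the implication can be reversed. All locally compact groups below are second countable, and all actions are continuous.

\begin{introthm}\label{thm: cube}
Let $G$ be a totally disconnected locally compact group acting properly and cocompactly by automorphisms on a locally finite CAT(0) cube complex. The following are equivalent:
\begin{enumerate}[(1)]
\item $L(G)$ is amenable;
\item $C^*(G)$ is nuclear;
\item $G$ has a closed cocompact amenable subgroup.
\end{enumerate}
\end{introthm}

\noindent The group is not assumed to be unimodular, to contain a lattice, or to act without fixed points at infinity. The theorem covers all closed cocompact groups of automorphisms of finite products of locally finite trees, and of locally finite right-angled buildings. Since type I von Neumann algebras are amenable, we obtain the following.

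\begin{introcor}\label{cor: conjecture}
A locally compact group of type I which acts properly and cocompactly by automorphisms on a locally finite CAT(0) cube complex has a closed cocompact amenable subgroup.
\end{introcor}

We deduce Theorem~\ref{thm: cube} from a result that involves neither cubes nor cocompactness. It concerns groups with a \emph{rank one element} in the sense of Definition~\ref{def: rank one}. This notion includes rank one isometries of proper CAT(0) spaces and loxodromic isometries of proper hyperbolic spaces.

\begin{introthm}\label{thm: rank one}
Let $G$ be a totally disconnected locally compact group acting properly and isometrically on a proper geodesic space. Suppose that $G$ has a rank one element, with attracting point $\xi^+$. The following are equivalent:
\begin{enumerate}[(1)]
\item $L(G)$ is amenable;
\item $C^*(G)$ is nuclear;
\item $G$ has a closed cocompact amenable subgroup;
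\item $G$ is amenable or the orbit $G\xi^+$ is compact.
\end{enumerate}
\end{introthm}

\noindent Even for hyperbolic groups this goes beyond \cite{CKM23,Gla23}, because it removes unimodularity and weakens the type I hypothesis.

\begin{introcor}\label{cor: hyperbolic}
Let $G$ be a hyperbolic locally compact group. If $L(G)$ is amenable, and in particular if $G$ is of type I, then $G$ has a closed cocompact amenable subgroup.
\end{introcor}

Our method has a parallel in the study of graph products by Charlesworth, de Santiago, Hayes, Jekel, Kunnawalkam Elayavalli and Nelson \cite[Sections 3, 5 and 6]{CdSH}. They express amenability as a weak containment of bimodules, and decide it by decomposing the standard bimodule along words that are reduced relative to a pair of subgraphs. Such words can be concatenated without cancellation, and the factors can be recovered from the product. This yields orthogonality relations and fusion rules.

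We work with neighborhoods $U^-$ and $U^+$ of the fixed points of a rank one element, both invariant under a compact open subgroup $K$. We call $s\in G$ \emph{reduced} if it maps the complement of $U^-$ into $U^+$. The factors of a product can here be recovered only up to a bounded ambiguity, but that is enough to prove the following estimate. Here $|s|$ is the displacement of a base point and $\Delta$ is the modular function; the precise setting is fixed in Section~\ref{sec: rank one}.

\begin{introthm}\label{thm: count}
Let $G$ be as in Theorem~\ref{thm: rank one}, and suppose that $L(G)$ is amenable. For every $\ell\geq0$ there is a constant $C_\ell$ with the following property. If $S\subseteq\ker\Delta$ is a finite set of reduced elements lying in distinct $K$-double cosets, and $\bigl||s|-|s'|\bigr|\leq\ell$ for all $s,s'\in S$, then $\#S\leq C_\ell^2$.
\end{introthm}

\noindent For a discrete group, a paradoxical decomposition as in \cite[Appendix C]{CdSH} would give a bound of this kind. That argument conjugates by unitaries, and the Hecke operators $t_s$ attached to double cosets are far from unitary. What we use instead is that they are simultaneously triangular. As a result, $\sum_{s\in S} t_s\otimes\overline{t_s}$ has spectral radius at most $C_\ell\sqrt{\#S}$ on the coarse bimodule, and at least $\#S$ on the standard one.

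The conjecture remains open in general. In particular, we do not treat irreducible Euclidean buildings of dimension at least two.

\tableofcontents

\section{Preliminaries}

\subsection{Groups and their von Neumann algebras}\label{sec: vN}

A von Neumann algebra is \emph{amenable} if it is injective. This property passes to corners and to ranges of conditional expectations. If $H\leq G$ is open, compression to $L^2(H)$ gives a conditional expectation $L(G)\to L(H)$. If $W\leq G$ is compact and normal, then $L(G/W)$ is a direct summand of $L(G)$. Hence amenability of $L(G)$ passes to $L(H)$ and to $L(G/W)$. If $C^*(G)$ is nuclear, then $L(G)$ is amenable.

Let $(N,\tau)$ be an amenable tracial von Neumann algebra, faithfully represented on $\cH$. Then the standard bimodule $L^2(N)$ is weakly contained in the coarse bimodule \cite{Con76} (see also \cite[Theorem 6.2.7]{BO08}). Evaluating at the trace vector gives
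\begin{equation}\label{eq: connes}
\sum_i\tau(x_i^*x_i)\leq\Bigl\|\sum_i x_i\otimes\overline{x_i}\Bigr\|_{B(\cH\otimes\overline{\cH})}
\end{equation}
for every finite family $(x_i)$ in $N$.

We will also use a standard consequence of the Baire category theorem. If $G$ acts on a Hausdorff space, an orbit $G\xi$ is compact if and only if the stabilizer $G_\xi$ is cocompact. In that case the orbit map $G\to G\xi$ is open.

\subsection{Rank one elements}\label{sec: rank one}

Let $G$ be a totally disconnected locally compact group acting isometrically on a proper geodesic space $(X,d)$ with base point $o$. Write $|g|=d(o,go)$ and $B_r=\{g\in G:|g|\leq r\}$. We assume that the action is \emph{proper}, meaning that each $B_r$ is compact. Let $\oX$ be a compact metrizable space that contains $X$ as a dense open subset, and to which the action extends continuously.

\begin{defn}\label{def: rank one}
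An element $a\in G$ has \textbf{rank one} if there are distinct points $\xi^-,\xi^+\in\oX\setminus X$ such that:
\begin{enumerate}
\item[(R1)] for all neighborhoods $V^\pm$ of $\xi^\pm$, we have $a^n(\oX\setminus V^-)\subseteq V^+$ for all large $n$;
\item[(R2)] there are neighborhoods $U^\pm$ of $\xi^\pm$ and $R>0$ such that every geodesic segment from $U^-\cap X$ to $U^+\cap X$ passes within $R$ of $o$.
\end{enumerate}
\end{defn}

If $X$ is CAT(0) and $\oX$ is its visual compactification, these conditions hold for every isometry with an axis that bounds no flat half-plane \cite[Lemmas III.3.1 and III.3.3]{Bal95}. In particular they hold for contracting isometries. If $X$ is hyperbolic and $\oX$ is its Gromov compactification, they hold for every loxodromic isometry \cite[Chapters 7 and 8]{GdlH90}.

The inclusion in (R1) is equivalent to $a^{-n}(\oX\setminus V^+)\subseteq V^-$. Thus $a^{-1}$ has rank one, with the roles of $\xi^+$ and $\xi^-$ exchanged. Condition (R1) also implies that $a$ fixes $\xi^\pm$ and that $|a^n|\to\infty$. By dominated convergence, every probability measure $\mu$ on $\oX$ satisfies
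\begin{equation}\label{eq: measure}
a^n\mu\longrightarrow\mu(\{\xi^-\})\,\delta_{\xi^-}+\bigl(1-\mu(\{\xi^-\})\bigr)\delta_{\xi^+}\qquad\text{in the weak$^*$ topology.}
\end{equation}

From now on we fix a rank one element $a$. Condition (R2) survives shrinking $U^\pm$, and the compact open subgroups of $G$ form a neighborhood basis of the identity. We may therefore fix $U^\pm$, $R$ and a compact open subgroup $K\subseteq B_1$ such that, in addition to (R2),
\begin{center}
$U^-$ and $U^+$ are open and $K$-invariant, and their closures are disjoint and do not contain $o$.
\end{center}
We often use (R2) after a translation: a geodesic from $gU^-$ to $gU^+$ passes within $R$ of $go$.

\begin{lem}\label{lem: geodesics}
\leavevmode
\begin{enumerate}[(i)]
\item If a geodesic starting at $x$ passes within $R$ of both $y$ and $z$, then $d(y,z)\leq4R+|d(x,y)-d(x,z)|$.
\item For every bounded $B\subseteq X$ there is $R_B$ such that each geodesic from a point of $B$ to a point $a^mo$, $m\geq0$, lies in the $R_B$-neighborhood of $\ang a o$.
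\item $\#\{j\in\bZ:|a^j|\leq r\}=O(r)$ as $r\to\infty$.
\end{enumerate}
\end{lem}

\begin{proof}
(i): The geodesic is within $R$ of $y$ at a time that differs from $d(x,y)$ by at most $R$, and likewise for $z$.

(ii): Choose $n_0$ such that $a^{-n}B\subseteq U^-$ and $a^no\in U^+$ for $n\geq n_0$. If $m<2n_0$, the geodesic has bounded length. Otherwise it passes within $R$ of $a^no$ for every $n_0\leq n\leq m-n_0$, say at time $t_n$. We have $|t_{n+1}-t_n|\leq 2R+|a|$, and $t_{n_0}$ and $t_{m-n_0}$ are at bounded distance from the initial and final times. So every time is at bounded distance from some $t_n$.

(iii): Take $n_0$ as above for $B=\{o\}$, and let $j,j'\geq n_0$. For large $m$, a geodesic from $o$ to $a^mo$ passes within $R$ of $a^jo$ and $a^{j'}o$. If $|a^j|$ and $|a^{j'}|$ differ by at most $1$, then $|a^{j-j'}|\leq4R+1$ by (i), and this bounds $|j-j'|$. Thus each interval of length one contains $|a^j|$ for boundedly many $j\geq n_0$. Finally, $|a^{-j}|=|a^j|$.
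\end{proof}

The stabilizers $G_{\xi^+}$ and $G_{\xi^-}$ are amenable; see Proposition~\ref{prop: stabilizer}. Consequently, if $G$ is not amenable, then both have infinite index.

\section{Relatively reduced elements}\label{sec: reduced}

In this section we study elements that resemble the relatively reduced words of \cite[Section 3]{CdSH}. We first show that a product of such elements almost determines its factors. We then construct many of them.

\subsection{Concatenation and factorization}

\begin{defn}
An element $s\in G$ is \textbf{reduced} (relative to $U^-$ and $U^+$) if $s(\oX\setminus U^-)\subseteq U^+$, or equivalently if $s^{-1}(\oX\setminus U^+)\subseteq U^-$.
\end{defn}

The reduced elements form a semigroup which is a union of $K$-double cosets. In a free group with free generator $a$, one can let $U^\pm$ consist of the reduced words beginning with $a^{\pm1}$. Every reduced word that begins and ends with $a$ is then reduced in our sense.

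For $\ell\geq0$, let $C_\ell$ be the number of cosets $Kg$ that meet the compact set $B_{4R+\ell+4}$.

\begin{lem}\label{lem: factorization}
Let $S$ be a set of reduced elements such that $\bigl||s|-|s'|\bigr|\leq\ell$ for all $s,s'\in S$.
\begin{enumerate}[(i)]
\item If $yx^{-1}\in KSK$ and $xo\notin U^-$, then $yo\in U^+$.
\item For each $y\in G$, at most $C_\ell$ cosets $Kx$ satisfy $xo\in U^+$ and $yx^{-1}\in KSK$.
\item For each $x\in G$, at most $C_\ell$ cosets $Ky$ satisfy $yo\in U^-$ and $yx^{-1}\in KSK$.
\end{enumerate}
\end{lem}

\begin{proof}
(i): This holds because $yx^{-1}$ is reduced.

(ii): Fix a geodesic $\gamma$ from $y^{-1}o$ to $o$. Let $x$ be as in the statement and put $u=yx^{-1}$. Since $u$ is reduced and $o\notin U^+$, we have $u^{-1}o\in U^-$. The geodesic $x\gamma$ runs from $u^{-1}o\in U^-$ to $xo\in U^+$, so it passes within $R$ of $o$. That is, $\gamma$ passes within $R$ of $x^{-1}o$. Moreover, $d(y^{-1}o,x^{-1}o)=|u|$, and $|u|$ is within $2$ of $|s|$ for some $s\in S$.

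If $x'$ is a second such element, Lemma~\ref{lem: geodesics}(i) now gives
\[
|x'x^{-1}|=d(x'^{-1}o,x^{-1}o)\leq4R+\ell+4.
\]
Hence $x'\in B_{4R+\ell+4}\,x$, and this set meets exactly $C_\ell$ cosets $Kx'$.

(iii): Apply (ii) to $a^{-1}$ and $S^{-1}$, with $U^+$ and $U^-$ exchanged.
\end{proof}

\subsection{Constructing reduced elements}

We need reduced elements on which the modular function is trivial, and so we look for commutators. Throughout this subsection we write $D=\oX\setminus U^-$. This is a compact $K$-invariant set containing $o$ and $U^+$.

\begin{lem}\label{lem: commutator}
Suppose that $G$ is not amenable. If $V\subseteq\oX$ is open and meets $G\xi^+$, then there is $b\in\ker\Delta$ with $bD\subseteq V$.
\end{lem}

\begin{proof}
Choose $g$ with $g\xi^+\in V$. A group is not a finite union of cosets of subgroups of infinite index \cite{Neu54}. So there is an element $y$ outside $G_{\xi^-}\cup G_{\xi^+}g^{-1}$, that is, with $y\xi^-\neq\xi^-$ and $yg\xi^+\neq\xi^+$. By (R1), for large $k$ the element $x=a^{-k}y$ satisfies
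\[
xg\xi^+\in U^-\qquad\text{and}\qquad x\xi^-\neq\xi^-.
\]
The first condition says that the compact set $g^{-1}x^{-1}D$ does not contain $\xi^+$. The second allows us to choose a compact neighborhood $D'$ of $x\xi^-$ that does not contain $\xi^-$. By (R1), for large $n$ we have
\[
a^{-n}g^{-1}x^{-1}D\subseteq x^{-1}D'\qquad\text{and}\qquad a^nD'\subseteq g^{-1}V.
\]
The commutator $b=(ga^n)\,x\,(ga^n)^{-1}x^{-1}$ therefore maps $D$ into $V$.
\end{proof}

\begin{prop}\label{prop: many}
Suppose that $G$ is not amenable. There is $\ell\geq0$ with the following property. If $G\xi^+\cap U^+$ contains $m$ distinct $K$-orbits, then there are reduced elements $s_1,\dots,s_m\in\ker\Delta$, lying in distinct $K$-double cosets, such that $\bigl||s_i|-|s_j|\bigr|\leq\ell$ for all $i,j$.
\end{prop}

\begin{proof}
By Lemma~\ref{lem: commutator}, there is $c\in\ker\Delta$ with $cD\subseteq U^+\subseteq D$. Set $\ell=|c|$. The sequence $(c^no)_{n\geq0}$ is unbounded. Indeed, otherwise two of its terms would be arbitrarily close, so $c^no$ would come arbitrarily close to $o$ with $n\geq1$. This is impossible because $c^no\in U^+$ and $o\notin\overline{U^+}$.

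The $m$ given orbits are disjoint compact subsets of $U^+$. As $K$ is compact, they have pairwise disjoint $K$-invariant open neighborhoods $V_1,\dots,V_m\subseteq U^+$. By Lemma~\ref{lem: commutator}, choose $b_i\in\ker\Delta$ with $b_iD\subseteq V_i$, and let $r=\max_i|b_i|$. For each $i$, the sequence $(|b_ic^n|)_{n\geq0}$ starts at or below $r$, is unbounded, and changes by at most $\ell$ at each step. So there is $n_i\geq0$ such that $s_i=b_ic^{n_i}$ satisfies $r\leq|s_i|\leq r+\ell$.

We have $s_iD\subseteq V_i$, so $s_i$ is reduced. Also $Ks_iKo\subseteq V_i$, so the double cosets $Ks_iK$ are distinct.
\end{proof}

\section{Amenability via bimodules}\label{sec: bimodules}

Let $H=\ker\Delta$. It contains $K$, so it is an open unimodular subgroup. Normalize its Haar measure so that $K$ has measure one, and let $p_K\in L(H)$ be the projection given by convolution with $1_K$. The algebra
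\[
N=p_KL(H)p_K
\]
acts faithfully on $\cH=p_KL^2(H)=\ell^2(K\backslash H)$. The Plancherel trace restricts to the faithful normal tracial state $\tau(x)=\ang{x\delta_K,\delta_K}$ on $N$.

For $s\in H$, let $d_s$ be the measure of $KsK$, and let $t_s\in N$ be convolution by $d_s^{-1/2}1_{KsK}$. Its matrix is
\[
\ang{t_s\delta_{Kx},\delta_{Ky}}=\begin{cases}d_s^{-1/2}&\text{if }yx^{-1}\in KsK,\\0&\text{otherwise.}\end{cases}
\]
By unimodularity, every row and every column has exactly $d_s$ nonzero entries. The entries are real, so we may identify $\overline{\cH}$ with $\cH$ and $\overline{t_s}$ with $t_s$.

\subsection{The coarse and standard bimodules}

Decompose $\cH=\cH_+\oplus\cH_0\oplus\cH_-$. Here $\cH_\pm$ is spanned by the vectors $\delta_{Kx}$ with $xo\in U^\pm$, and $\cH_0$ is spanned by the remaining basis vectors. For $\alpha\in\{+,0,-\}$, let $t_s^\alpha$ be the compression of $t_s$ to $\cH_\alpha$. In this subsection, $S$ is a set as in Theorem~\ref{thm: count}, $m=\#S$, and $C=C_\ell$ is the constant of Lemma~\ref{lem: factorization}.

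The next lemma plays the role of the orthogonality relations for relatively reduced words in \cite{CdSH}.

\begin{lem}\label{lem: rows}
For $s\in S$ we have $t_s(\cH_+\oplus\cH_0)\subseteq\cH_+$. Moreover,
\[
\sum_{s\in S}t_s^+(t_s^+)^*\leq C\qquad\text{and}\qquad\sum_{s\in S}(t_s^-)^*t_s^-\leq C.
\]
\end{lem}

\begin{proof}
The first assertion is Lemma~\ref{lem: factorization}(i).

Consider the row operator $T=(t_s^+)_{s\in S}\colon\bigoplus_S\cH_+\to\cH_+$. The rows of its matrix are indexed by cosets $Ky$, and the columns by pairs $j=(s,Kx)$. Each column has $\ell^2$-norm at most one. The double cosets $KsK$ are disjoint, so a nonzero entry in row $Ky$ is determined by its coset $Kx$. By Lemma~\ref{lem: factorization}(ii), each row thus has at most $C$ nonzero entries. The Cauchy--Schwarz inequality gives
\[
\|T\zeta\|^2=\sum_{Ky}\Bigl|\sum_jT_{Ky,j}\zeta_j\Bigr|^2\leq C\sum_j|\zeta_j|^2\sum_{Ky}|T_{Ky,j}|^2\leq C\|\zeta\|^2.
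\]
Hence $TT^*\leq C$, which is the first inequality. For the second, apply the same argument to the row $((t_s^-)^*)_{s\in S}$, using Lemma~\ref{lem: factorization}(iii).
\end{proof}

\begin{prop}\label{prop: coarse}
The operator $Z=\sum_{s\in S}t_s\otimes t_s$ on $\cH\otimes\cH$ has spectral radius at most $C\sqrt m$.
\end{prop}

\begin{proof}
By Lemma~\ref{lem: rows}, each $t_s$ is upper triangular for the decomposition $\cH_+\oplus\cH_0\oplus\cH_-$, and $t_s^0=0$. Hence $Z$ is upper triangular with respect to the nine summands $\cH_\alpha\otimes\cH_\beta$, ordered lexicographically. Its spectrum is contained in the union of the spectra of the diagonal blocks
\[
Z_{\alpha\beta}=\sum_{s\in S}t_s^\alpha\otimes t_s^\beta .
\]
These vanish if $\alpha=0$ or $\beta=0$. Lemma~\ref{lem: rows} shows that $\|t_s^\beta\|^2\leq C$ for all $s$ and $\beta$. Writing $Z_{\alpha\beta}$ as a row times a column, we get
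\begin{align*}
\|Z_{+\beta}\|&\leq\Bigl\|\sum_st_s^+(t_s^+)^*\Bigr\|^{1/2}\Bigl\|\sum_s(t_s^\beta)^*t_s^\beta\Bigr\|^{1/2}\leq\sqrt C\sqrt{mC},\\
\|Z_{-\beta}\|&\leq\Bigl\|\sum_st_s^\beta(t_s^\beta)^*\Bigr\|^{1/2}\Bigl\|\sum_s(t_s^-)^*t_s^-\Bigr\|^{1/2}\leq\sqrt{mC}\sqrt C.\qedhere
\end{align*}
\end{proof}

For the standard bimodule we do not need the full fusion rules for double cosets. It is enough that their multiplicities are nonnegative integers.

\begin{lem}\label{lem: fusion}
For $w=(s_1,\dots,s_n)\in H^n$, the product $t_w=t_{s_1}\cdots t_{s_n}$ satisfies $\tau(t_w^*t_w)\geq1$.
\end{lem}

\begin{proof}
The matrix of $d_s^{1/2}t_s$ has entries in $\{0,1\}$ and column sums $d_s$. Let $d_w=d_{s_1}\cdots d_{s_n}$. Then $f=d_w^{1/2}t_w\delta_K$ is a function on $K\backslash H$ with nonnegative integer values and total sum $d_w$. Therefore $\|f\|_2^2\geq d_w$, and $\tau(t_w^*t_w)=\|f\|_2^2/d_w\geq1$.
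\end{proof}

\subsection{Proofs of Theorems~\ref{thm: count} and \ref{thm: rank one}}

\begin{proof}[Proof of Theorem~\ref{thm: count}]
Since $H$ is open, $L(H)$ is amenable, and so is its corner $N$. By Lemma~\ref{lem: fusion} and \eqref{eq: connes}, for every $n$,
\[
m^n\leq\sum_{w\in S^n}\tau(t_w^*t_w)\leq\Bigl\|\sum_{w\in S^n}t_w\otimes t_w\Bigr\|=\|Z^n\|.
\]
Taking $n$th roots and applying Proposition~\ref{prop: coarse} gives $m\leq C_\ell\sqrt m$. Thus $m\leq C_\ell^2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm: rank one}]
If $G$ is amenable, then all four conditions hold. So assume that it is not. The orbits $O=G\xi^+$ and $G\xi^-$ are then infinite.

\medskip\noindent(1) $\implies$ (4): By Proposition~\ref{prop: many} and Theorem~\ref{thm: count}, the set $O\cap U^+$ consists of finitely many $K$-orbits. It is therefore compact. As $U^+$ is open, it follows that $\overline O\cap U^+=O\cap U^+$.

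Let $\eta\in\overline O$. Since $G$ does not fix $\xi^-$, there is $g\in G$ with $g\eta\neq\xi^-$. For large $n$, (R1) gives $a^ng\eta\in\overline O\cap U^+\subseteq O$. Hence $\eta\in O$, and $O$ is compact.

\medskip\noindent(4) $\implies$ (3): The stabilizer $G_{\xi^+}$ is cocompact, and it is amenable by Proposition~\ref{prop: stabilizer}.

\medskip\noindent(3) $\implies$ (4): Let $P$ be a closed cocompact amenable subgroup, and let $\mu$ be a $P$-invariant probability measure on $\oX$. The orbit $G\mu$ is weak$^*$ compact. By \eqref{eq: measure}, some $g\mu$ is supported in $\{\xi^-,\xi^+\}$. A subgroup of index at most two in $gPg^{-1}$ then fixes $\xi^+$ or $\xi^-$, so one of $G\xi^+$ and $G\xi^-$ is compact. If $G\xi^-$ is compact, take a point $\eta\neq\xi^-$ in it. Then $\xi^+=\lim_na^n\eta\in G\xi^-$, so the two orbits coincide.

\medskip\noindent(4) $\implies$ (2): Combine Lemma~\ref{lem: linear}, applied to $G$ itself, with Lemma~\ref{lem: nuclear}.

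\medskip\noindent(2) $\implies$ (1): This holds for every locally compact group.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor: hyperbolic}]
We may assume that $G$ is not amenable. By \cite[Section 5]{CCMT15}, there is a compact normal subgroup $W$ such that $G/W$ is either a virtually connected adjoint simple Lie group of rank one, or totally disconnected. In the first case, a minimal parabolic subgroup of $G/W$ is cocompact and amenable. In the second, $G/W$ acts properly and cocompactly on an unbounded locally finite hyperbolic graph, and so it contains a loxodromic element. Since $L(G/W)$ is amenable, Theorem~\ref{thm: rank one} applies. In both cases, the preimage in $G$ of a closed cocompact amenable subgroup of $G/W$ is the required subgroup.
\end{proof}

\section{Products and cube complexes}\label{sec: products}

Rank rigidity will split a cube complex into irreducible factors, and each factor carries a geometric action of an open subgroup. Theorem~\ref{thm: rank one} then gives a compact orbit in the boundary of each factor separately. To combine these orbits, we must be able to move in one factor while fixing the others. The following lemma does this. For trees it goes back to Burger and Mozes \cite{BM00}, and the proof is a variant of the contraction group arguments of \cite{BW04}.

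\begin{lem}\label{lem: kernel}
In the setting of Section~\ref{sec: rank one}, suppose that $G$ is not amenable and that $O=G\xi^+$ is compact. If $\rho$ is a continuous homomorphism from $G$ to a profinite group, then $\ker\rho$ acts transitively on $O$.
\end{lem}

\begin{proof}
Fix $\eta\in O\setminus\{\xi^-\}$, and choose $j$ with $\eta\in a^{-j}U^+$. Set $r=4R+1+2|a^j|$. We claim that every open normal subgroup $G'\leq G$ contains an element $u\in B_r$ with $u\xi^+=\eta$.

The orbit map is open, so $(K\cap G')\xi^+$ is a neighborhood of $\xi^+$ in $O$. By (R1), we can choose $n$ so large that
\[
a^n\eta\in(K\cap G')\xi^+,\qquad a^{-n}o\in U^-,\qquad a^{-n}Ko\subseteq a^{-j}U^-.
\]
Write $a^n\eta=k\xi^+$ with $k\in K\cap G'$, and put $u=a^{-n}ka^n\in G'$. Then $u\xi^+=\eta$. The point $x=a^{-n}o$ satisfies $ux=a^{-n}ko\in a^{-j}U^-$ and $d(x,ux)\leq1$.

Choose $m$ so large that $a^mo\in U^+$ and $ua^mo\in a^{-j}U^+$, and let $\gamma$ be a geodesic from $x$ to $a^mo$. Then $\gamma$ passes within $R$ of $o$, so $u\gamma$ passes within $R$ of $uo$. Also, $u\gamma$ runs from $a^{-j}U^-$ to $a^{-j}U^+$, so it passes within $R$ of $a^{-j}o$. The distances $d(ux,uo)=d(x,o)$ and $d(ux,a^{-j}o)$ differ by at most $1+|a^j|$. Lemma~\ref{lem: geodesics}(i) gives $d(uo,a^{-j}o)\leq4R+1+|a^j|$. Thus $|u|\leq r$, proving the claim.

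Now $\ker\rho$ is the intersection of a downward directed family of open normal subgroups $G'$. The sets $\{u\in G'\cap B_r:u\xi^+=\eta\}$ are compact and nonempty, so they have a common element. Hence the $\ker\rho$-orbit of $\xi^+$ contains $O\setminus\{\xi^-\}$. The orbits of this normal subgroup on the infinite set $O$ all have the same cardinality, so there is only one.
\end{proof}

We use the following results of Caprace and Sageev \cite[Propositions 2.6 and 3.5, and Theorem A]{CS11}. A CAT(0) cube complex is \emph{essential} if every half-space contains points arbitrarily far from its bounding hyperplane. It is \emph{irreducible} if it is not a nontrivial product.

\begin{thm}[Caprace--Sageev]\label{thm: CS}
Let a group $\Gamma$ act cocompactly by automorphisms on an unbounded locally finite CAT(0) cube complex $X$.
\begin{enumerate}[(i)]
\item After a cubical subdivision if necessary, $X$ has an essential $\Gamma$-invariant convex subcomplex $Y$. It decomposes as $Y=Y_1\times\dots\times Y_q$ with each $Y_i$ unbounded, essential and irreducible, and $\Gamma$ permutes the factors.
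\item If $X$ is essential and irreducible, then $\Gamma$ contains a contracting isometry of $X$.
\end{enumerate}
\end{thm}

Because the action is cocompact and $X$ is locally finite, these statements allow $\Gamma$ to have fixed points at infinity.

\subsection{Proof of Theorem~\ref{thm: cube}}

We may assume that $G$ is not compact. Take $Y=Y_1\times\dots\times Y_q$ as in Theorem~\ref{thm: CS}(i), with a base vertex $o=(o_1,\dots,o_q)$. The action of $G$ on $Y$ is proper and cocompact, and its kernel $W$ is compact. Let $G'$ be the open normal subgroup of finite index that preserves each factor. Then $G'/W$ is a closed subgroup of $\prod_i\Aut(Y_i)$.

Let $Y_i'=\prod_{j\neq i}Y_j$, and let $H_i\leq G'$ be the stabilizer of the vertex $(o_j)_{j\neq i}$ of $Y'_i$. We record three properties of this open subgroup.
\begin{itemize}
\item $H_i$ acts properly and cocompactly on $Y_i$. Indeed, $G'$ has finitely many orbits of vertices in $Y$, and an element of $G'$ that maps one vertex of the fiber $Y_i\times\{(o_j)_{j\neq i}\}$ to another lies in $H_i$.
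\item $H_i$ contains a rank one element $a_i$ for its action on $Y_i$, by Theorem~\ref{thm: CS}(ii). We denote its fixed points in the visual boundary by $\xi_i^\pm$.
\item For $g\in G'$, the group $H_i\cap gH_ig^{-1}$ has finite index in $H_i$ and in $gH_ig^{-1}$, because $Y_i'$ is connected and locally finite.
\end{itemize}
Let $I$ be the set of indices $i$ for which $H_i$ is not amenable, and consider the condition
\begin{equation}\label{eq: star}
O_i=H_i\xi_i^+\text{ is compact for every }i\in I.\tag{$*$}
\end{equation}

If (1) holds, then each $L(H_i)$ is amenable. If (3) holds with a subgroup $P_0$, then the $H_i$-orbits in the compact space $G/P_0$ are open, hence closed, so $H_i\cap P_0$ is cocompact in $H_i$. In either case, Theorem~\ref{thm: rank one} gives \eqref{eq: star}. Since (2) implies (1), it remains to show that \eqref{eq: star} implies both (3) and (2). Assume \eqref{eq: star}.

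\medskip\noindent\textbf{Claim 1:} For $i\in I$, the set $O_i$ is $G'$-invariant.

\noindent Let $g\in G'$. Some positive power of $ga_ig^{-1}$ lies in $H_i$. Its iterates push every point other than $g\xi_i^-$ towards $g\xi_i^+$. As $O_i$ is infinite, closed and $H_i$-invariant, it contains $g\xi_i^+$. Thus $G'\xi_i^+=O_i$.

\medskip\noindent\textbf{Claim 2:} For $i\notin I$, after replacing $a_i$ by $a_i^{-1}$ if necessary, the orbit $G'\xi_i^+$ is finite.

\noindent Let $F_i$ be the set of points of $\overline{Y_i}$ with finite $H_i$-orbit. It is $G'$-invariant by the third property above, and it is contained in $\{\xi_i^-,\xi_i^+\}$ by (R1). The amenable group $H_i$ fixes a probability measure on $\overline{Y_i}$, and by \eqref{eq: measure} this measure has finite support. Hence $F_i$ is nonempty, which proves the claim.

\medskip Let $P$ be the stabilizer in $G'$ of $(\xi_i^+)_{i\in I}$. By Claim 2, a closed subgroup $P_1$ of finite index in $P$ fixes $\xi_i^+$ for every $i$. Then $P_1/W$ is a closed subgroup of $\prod_i\Aut(Y_i)_{\xi_i^+}$. This product is amenable, by Proposition~\ref{prop: stabilizer} applied to each $\Aut(Y_i)$. Therefore $P$ is amenable.

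For $i\in I$, let $M_i$ be the kernel of the action of $G'$ on $Y_i'$. It is also the kernel of the homomorphism from $H_i$ to a vertex stabilizer in $\Aut(Y_i')$, which is a profinite group. By Lemma~\ref{lem: kernel}, $M_i$ is transitive on $O_i$. Let $M$ be the preimage in $G'$ of $\prod_{i\in I}M_i/W\leq\prod_i\Aut(Y_i)$. This is a closed normal subgroup of $G'$, and it is transitive on the compact space $\prod_{i\in I}O_i$. By Claim 1, $G'$ acts on this space as well. Hence $P$ is cocompact in $G'$, and so in $G$. This proves (3). It also shows that $G'=MP$, so $G'/M$ is amenable.

For (2), let $K_i$ be the stabilizer of $o_i$ in $M_i$. By Lemma~\ref{lem: linear}, the elements of $M_i$ that move $o_i$ by at most $r$ lie in $O(r)$ double cosets of $K_i$. The double cosets in $M$ of the stabilizer of $o$ are products of these, so only $O(r^{\#I})$ of them meet $B_r$. By Lemma~\ref{lem: nuclear}, $C^*(M)$ is nuclear. Finally, a locally compact group has nuclear full $C^*$-algebra if some closed normal subgroup with amenable quotient does \cite[Propositions 1 and 14]{Gre78}. Applying this to $M\leq G'$ and then to $G'\leq G$ proves (2). \qed

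\begin{proof}[Proof of Corollary~\ref{cor: conjecture}]
The kernel $W$ of the action is compact, and $G/W$ is totally disconnected. As $L(G)$ is of type I, its direct summand $L(G/W)$ is amenable. Apply Theorem~\ref{thm: cube} to $G/W$ and take the preimage of the resulting subgroup.
\end{proof}

\appendix

\section{Stabilizers of fixed points}

Results of the following kind are well known for hyperbolic spaces \cite{Ada96} and for CAT(0) spaces \cite{Cap09}. We include a proof that uses only Definition~\ref{def: rank one}. It relies on the structure of two-ended groups: a locally compact group with a discrete cocompact infinite cyclic subgroup is an extension of a closed subgroup of $\operatorname{Isom}(\bR)$ by a compact normal subgroup (see \cite{Abe74} and \cite[Section 5]{CCMT15}).

\begin{prop}\label{prop: stabilizer}
In the setting of Section~\ref{sec: rank one}, the groups $G_{\xi^+}$ and $G_{\xi^-}$ are amenable.
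\end{prop}

\begin{proof}
By symmetry it suffices to treat $P=G_{\xi^+}$. Let $p\in P$. For large $n$, the point $o$ lies in $a^nU^-\cap pa^nU^-$. Given such an $n$, the set $a^nU^+\cap pa^nU^+$ is a neighborhood of $\xi^+$, so it contains $a^mo$ for large $m$. A geodesic from $o$ to $a^mo$ then passes within $R$ of both $a^no$ and $pa^no$. Since $\bigl||pa^n|-|a^n|\bigr|\leq|p|$, parts (i) and (ii) of Lemma~\ref{lem: geodesics} give
\[
|a^{-n}pa^n|\leq4R+|p|\qquad\text{and}\qquad d\bigl(a^{-n}pa^no,\ang ao\bigr)\leq R+R_{\{o\}}
\]
for all large $n$.

Fix a free ultrafilter $\omega$ on $\bN$. By the first inequality, $\phi(p)=\lim_{n\to\omega}a^{-n}pa^n$ exists. This defines a homomorphism of abstract groups $\phi\colon P\to G$ with $\phi(a)=a$. By the second inequality, the discrete subgroup $\ang a$ is cocompact in the closure $E$ of $\phi(P)$. Hence $E$ has a compact normal subgroup $E_0$ with solvable quotient. Let $P_0=\phi^{-1}(E_0)$, so that $P/P_0$ is solvable.

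Since $G$ is totally disconnected, $E_0$ is contained in a compact open subgroup $V$. For a finite set $F\subseteq P_0$, we have $a^{-n}Fa^n\subseteq V$ for some $n$. So $F$ lies in a compact subgroup of $P$.

Now let $P$ act continuously and affinely on a nonempty compact convex set. Every finite subset of $P_0$ has a common fixed point, so by compactness $P_0$ has one. The solvable group $P/P_0$ acts on the compact convex set of $P_0$-fixed points, and therefore has a fixed point there. Thus $P$ is amenable.
\end{proof}

\section{Growth of double cosets and nuclearity}

The first lemma is a coarse version of the Cartan decomposition of a group acting transitively on the boundary of a tree.

\begin{lem}\label{lem: linear}
In the setting of Section~\ref{sec: rank one}, suppose that $G$ is not amenable and that $O=G\xi^+$ is compact. Let $M\leq G$ be a closed subgroup acting transitively on $O$, and let $K'$ be a compact open subgroup of $M$. Then $M\cap B_r$ meets $O(r)$ double cosets of $K'$.
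\end{lem}

\begin{proof}
The set $O$ is infinite and closed, so it contains $\xi^-$ by (R1). Hence there is a compact set $Q\subseteq M$ with $M=QM_{\xi^+}=QM_{\xi^-}$. We claim that there is $R'$ such that every $g\in M$ can be written as $g=qp$ with $q\in Q$, $p\in M$ and $d(po,\ang ao)\leq R'$.

The point $g^{-1}o$ lies outside $U^+$ or outside $U^-$. By the symmetry between $a$ and $a^{-1}$, we may assume the former. Fix $k$, independent of $g$, with $\oX\setminus U^+\subseteq a^kU^-$. Write $g=qp$ with $q\in Q$ and $p\in M_{\xi^+}$. For large $m$ we have $p^{-1}a^mo\in a^kU^+$, so every geodesic from $g^{-1}o$ to $p^{-1}a^mo$ passes within $R$ of $a^ko$. After translating by $p$, this says that a geodesic from $q^{-1}o$ to $a^mo$ passes within $R$ of $pa^ko$. Lemma~\ref{lem: geodesics}(ii) with $B=Q^{-1}o$ gives $d(po,\ang ao)\leq R+R_B+|a^k|$, proving the claim.

If $|g|\leq r$, then $po$ is within $R'$ of a point $a^jo$ with $|a^j|\leq r+R'+\max_{q\in Q}|q|$. By Lemma~\ref{lem: geodesics}(iii), there are $O(r)$ such integers $j$. For each $j$, the elements $p\in M$ with $d(po,a^jo)\leq R'$ lie in a single left translate of $M\cap B_{2R'}$, and hence in boundedly many cosets $pK'$. Finally, $Q$ meets finitely many cosets $K'q$.
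\end{proof}

A \emph{filtration} of a unital $C^*$-algebra is an increasing sequence of finite-dimensional self-adjoint subspaces $A_n$ with dense union, such that $A_0=\bC1$ and $A_nA_m\subseteq A_{n+m}$. Kirchberg and Vaillant \cite{KV92} proved that a $C^*$-algebra is nuclear if it has a filtration for which $\dim A_n$ grows subexponentially.

\begin{lem}\label{lem: nuclear}
Let $M$ be a totally disconnected locally compact group acting properly and isometrically on a proper metric space. Suppose that, for some compact open subgroup $K_0$, the number of $K_0$-double cosets meeting $B_r$ is bounded by a polynomial in $r$. Then $C^*(M)$ is nuclear.
\end{lem}

\begin{proof}
Let $K'\leq K_0$ be an open subgroup contained in $B_1$, and let $p_{K'}\in C^*(M)$ be the corresponding projection. Each $K_0$-double coset is a union of at most $[K_0:K']^2$ double cosets of $K'$. Put $A_0=\bC p_{K'}$. For $n\geq1$, let $A_n$ be the span of the indicator functions of those $K'$-double cosets that are contained in $B_n$. This is a filtration of $p_{K'}C^*(M)p_{K'}$ with polynomial growth, so this corner is nuclear. As $K'$ decreases to the trivial group, the corners increase and have dense union in $C^*(M)$. Hence $C^*(M)$ is nuclear.
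\end{proof}

\end{document}
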